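# Four-polytopes fatter than 9, and arbitrarily fat tilings of space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct convex 4-polytopes of fatness arbitrarily close to 35/3 and complexity arbitrarily close to 64/3. The previous records, 9 and 16, were set by Ziegler in 2004. We also show that the fatness of periodic face-to-face tilings of ℝ³ by convex polytopes is unbounded, which answers a question from Ziegler's 2002 ICM lecture. The second construction also gives shellable, dual shellable 3-spheres of logarithmic fatness that are realized by complete fans. Hinman's spheres have inverse-Ackermann fatness.

## 1. Introduction

Let a 4-polytope or cellular 3-sphere have $f_i$ faces of dimension $i$ and $f_{03}$ vertex–facet incidences. Its *fatness* and *complexity* are

$$\frac{f_1+f_2-20}{f_0+f_3-10}\qquad\text{and}\qquad\frac{f_{03}-20}{f_0+f_3-10}.$$

How large these can be is the main open question about the cone of $f$-vectors of 4-polytopes [Z1]. The best previous results I know of are the following.

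* **Polytopes.** Eppstein, Kuperberg and Ziegler [EKZ] exceeded fatness 5.048, and Paffenholz [P] reached $6-\varepsilon$. Ziegler's projected products of polygons [Z2, SZ] have fatness $9-\varepsilon$ and complexity $16-\varepsilon$. These have remained the records; see [H].
* **Tilings.** Ziegler [Z1, §7] asked whether the fatness of normal face-to-face tilings of ℝ³ by convex polytopes is bounded. Equivalently, can the average number of vertices per tile and the average number of tiles per vertex both be large? He noted that a bound for tilings would give a bound for 4-polytopes.
* **Spheres.** Strongly regular 3-spheres can be arbitrarily fat [EKZ]. Hinman [H] constructed shellable, dual shellable ones with $f$-vector $(\Theta(n),\Theta(n\alpha(n)),\Theta(n\alpha(n)),\Theta(n))$, where $\alpha$ is the inverse Ackermann function. Neither construction comes with convex cells.

**Theorem 1.** *There is a sequence of convex 4-polytopes whose vectors $(f_0,f_1,f_2,f_3;f_{03})$, suitably rescaled, tend to $(0,16,19,3;64)$. Their fatness tends to $35/3$ and their complexity tends to $64/3$.*

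The fatness of a periodic tiling is $(f_1+f_2)/(f_0+f_3)$, with faces counted modulo translations. Periodic tilings are normal.

**Theorem 2.** *Let $N\to\infty$.*

1. *A tetrahedron has a face-to-face subdivision into convex polytopes, with undivided boundary, that has $O(N)$ vertices and cells and $\Omega(N\log N)$ edges.*
2. *There are periodic face-to-face tilings of ℝ³ by convex polytopes in which the fatness, the average number of vertices per tile, and the average number of tiles per vertex are all arbitrarily large.*
3. *There are shellable, dual shellable, strongly regular 3-spheres with $f$-vector $(\Theta(N),\Theta(N\log N),\Theta(N\log N),\Theta(N))$ that are realized by complete polyhedral fans in ℝ⁴.*

I do not settle whether the fatness of 4-polytopes is bounded. Theorem 2 shows that a bound cannot follow from convexity of the cells and shellability alone.

**Methods and credit.** The fat spheres of [EKZ] contain a surface with many edges, multiplied by a finely divided interval. Section 2 gives a linear-algebra condition under which this can be done inside a convex polytope. Section 3 defines a product of such surfaces. It is modelled on Ziegler's deformed products, and for polygons it recovers his value 9. Section 4 builds factors that are better than polygons. Its folding step is related to the surfaces of [MSW] and [RZ].

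Section 5 proves Theorem 2 and is independent of Sections 2–4. It follows Hinman in stacking cells over a convex polygon, but replaces his recursion by the golden rotation.

## 2. From framed surfaces to polytopes

A *surface* is a decomposition of a compact 2-manifold, possibly with boundary, into finitely many polygons, called faces. Any two faces meet in a common edge, in a common vertex, or not at all. We identify edges and faces with their vertex sets.

A *form* is a linear functional on $U=\mathbb R^5$. Suppose that each vertex $v$ carries two vectors $p_v,n_v\in U$, and let $\ell_v$ be their span. A form *supports* a set $W$ of vertices if it vanishes on $\ell_v$ for $v\in W$ and is positive on $p_v$ for $v\notin W$.

**Definition.** A *frame* of a surface consists of such vectors together with

* for each face $S$, a form $H_S$ that supports $S$;
* for each face $S$, a form $F_S$ with $F_S(p_v)=0$ and $F_S(n_v)=1$ for all $v\in S$;
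* for each boundary edge $e$, a form $D_e$ that supports $e$.

Thus the $p_v$ put the surface in convex position in projective 4-space. The $n_v$ move it so that each face stays flat and stays in its supporting hyperplane.

A sum of supporting forms supports the intersection of the sets. Hence every edge and every vertex is supported, and some form $G$ is positive on all $p_v$.

We may rescale $p_v$, $H_S$ and $D_e$ by positive numbers, add a multiple of $p_v$ to $n_v$, and add a multiple of $H_S$ to $F_S$. In particular, for any such $G$ we may assume

$$G(p_v)=1,\qquad G(n_v)=0\qquad\text{for all }v.\tag{1}$$

**Lemma 3.** *Let $\Sigma$ be a closed framed surface with $\mathsf v$ vertices, $\mathsf e$ edges and $\mathsf f$ faces. For every $M\ge2$ there is a 4-polytope with*

$$(f_0,f_1,f_2,f_3;f_{03})=M\,(\mathsf v,\ \mathsf v+\mathsf e,\ \mathsf e+\mathsf f,\ \mathsf f;\ 4\mathsf e)+O(1),$$

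*where the error bound depends only on $\Sigma$.*

*Proof.* Assume (1) and put $o=\sum_v p_v$. Normalize so that $H_S(o)=1$ and $F_S(o)=0$, and put $G_S=G-G(o)H_S$. For $0\le i\le M$ and $-1\le j\le M$ define

$$p_{v,i}=p_v+\varepsilon i\,n_v+\varepsilon^2i^2\,o,\qquad H_{S,j}=H_S-\varepsilon(2j+1)F_S+\varepsilon^2j(j+1)G_S .$$

If $v\in S$, then $H_{S,j}(p_{v,i})=\varepsilon^2(i-j)(i-j-1)$. If $v\notin S$, this value is positive for small $\varepsilon>0$.

Let $P$ be the section $G=1$ of the cone spanned by the $p_{v,i}$. The form $H_{S,j}$ cuts out a proper face of $P$ that contains exactly the generators with $v\in S$ and $i\in\{j,j+1\}$.

Divide $[0,M]$ into unit intervals. Intersecting the faces just found shows that every cell of $\Sigma\times[0,M]$ gives a proper face of $P$, with the same inclusions. Each cell lies in a chain of four nonempty cells. So $\dim P=4$, and each of these faces has the dimension of its cell.

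Fix a vertex $(v,i)$ with $0<i<M$. The complete flags of $P$ starting at this vertex are connected by moves that change one of the other three faces, and each move has a unique result. Since $(v,i)$ is an interior vertex of the 3-manifold $\Sigma\times[0,M]$, every such move on a flag of product cells can be made among product cells. Hence every proper face of $P$ containing $(v,i)$ is a product cell.

Any other proper face has all its vertices in layers $0$ and $M$. There are at most $2^{2\mathsf v}$ such faces, so counting product cells gives the formula. ∎

## 3. Products

A frame of a surface with nonempty boundary is *signed* by vectors $c,\zeta\in U$ if

$$H_S(c)>0,\qquad D_e(c)=0,\qquad D_e(\zeta)\ne0$$

for all faces $S$ and boundary edges $e$. The *sign* of $e$ is the sign of $D_e(\zeta)$. The frame is *alternating* if the two boundary edges at each boundary vertex have opposite signs.

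At a boundary vertex $v$ of a signed frame, the vectors $p_v,n_v,c,\zeta$ are independent. To see this, take a boundary edge $e$ and a face $S$ with $v\in e\subset S$, and apply $D_e,H_S,F_S$ in turn.

Let $A$ and $B$ be surfaces with alternating frames. Define $A\,\square\,B$ to be the subcomplex of $A\times B$ with the following faces:

* $S\times v$, for $S$ a face of $A$ and $v$ a boundary vertex of $B$;
* $a\times T$, for $a$ a boundary vertex of $A$ and $T$ a face of $B$;
* $e\times f$, for positive boundary edges $e$ of $A$ and $f$ of $B$.

At a vertex $(a,v)\in\partial A\times\partial B$, exactly one quadrilateral $e\times f$ joins the fan of faces from $A$ to the fan from $B$. So $A\,\square\,B$ is a surface, and these are its boundary vertices. The two boundary edges at such a vertex are copies of a negative edge of $A$ and a negative edge of $B$. Adding the quadrilaterals $e\times f$ with both edges negative gives a closed surface $\overline{A\,\square\,B}$.

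**Lemma 4.** *The surface $\overline{A\,\square\,B}$ has a frame, and $A\,\square\,B$ has an alternating frame.*

*Proof.* Let the frame of $A$ lie in $U$ and be signed by $c,\zeta$. Let that of $B$ lie in $U'$ and be signed by $c',\zeta'$.

**Normalizations.** Add large multiples of $c$ to $\zeta$ and of $c'$ to $\zeta'$, so that all $H_S(\zeta)$ and $H_T(\zeta')$ are positive. This changes no signs. Then arrange that $F_S(\zeta)=0$ for all faces $S$ of $A$.

At a boundary vertex $a$ of $A$, a positive combination $\mu_a$ of the two forms $D_e$ vanishes on $\zeta$. It supports $\{a\}$ and also vanishes on $c$. Put $b=\sum p_a$, summed over all vertices, and scale so that $\mu_a(b)=1$. Then $p_a,n_a,c,\zeta,b$ is a basis of $U$. Take $G=\sum\mu_a$ in (1), and note that $G(\zeta)=0$.

Define $\mu_v$ for the boundary vertices of $B$ in the same way, without fixing its scale. Let $C$ be the cone spanned by all the $p_v$ in $U'/\langle c',\zeta'\rangle$. It is pointed and its generators are nonzero, since $\sum\mu_v$ is positive on each of them.

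Fix a boundary vertex $v$ and a small $t>0$. The vector $p_v+tn_v$ lies outside $C$, because $C\cap\ker\mu_v$ is the ray of $p_v$. Adding a small multiple of $\sum p_w$ gives a vector $b'$ outside $C$ on which every $\mu_w$ is positive. Then $-b'$ is also outside $C$. By separation, some form $x_0$ vanishes on $b',\zeta',c'$ and is positive on all $p_w$.

Complete $x_0$ to coordinates $x_0,\dots,x_4$ on $U'$, where $x_1$ also vanishes on $b',\zeta',c'$, and $x_2,x_3,x_4$ are dual to $b',\zeta',c'$. Scale so that $\mu_v(b')=1$. For each boundary vertex $v$, the forms $x_0,x_1$ are independent on $\ell_v$, and $\mu_v$ is the unique form in $x_2+\langle x_0,x_1\rangle$ that vanishes on $\ell_v$.

**Vertices.** For each vertex $a$ of $A$ define $\Phi_a:U'\to U$ by

$$\Phi_a=x_0\,p_a+\varepsilon x_1\,n_a+\varepsilon^2x_2\,c+\varepsilon^3x_3\,\zeta+\varepsilon^4x_4\,b .$$

This map is invertible when $a\in\partial A$. Put $p_{(a,v)}=\Phi_ap_v$ and $n_{(a,v)}=\Phi_an_v$. As $\varepsilon\to0$, the vector $p_{(a,v)}$ tends to a positive multiple of $p_a$. The assertions below hold for small $\varepsilon>0$.

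**(a) Copies of cells of $A$.** Let $K$ support a subset $W$ of a face $S$, with $K(c)>0$, and let $v\in\partial B$. Scale so that $K(c)=1$. The forms

$$G\Phi_a,\qquad \varepsilon^{-1}F_S\Phi_a,\qquad \varepsilon^{-2}K\Phi_a$$

do not depend on $a\in W$, and they tend to $x_0,x_1,x_2$. So there are bounded coefficients $\alpha,\beta$ such that

$$K_v=K+\varepsilon\alpha F_S+\varepsilon^2\beta G$$

vanishes on $\ell_{(a,v)}$ for all $a\in W$.

We have $K_v\to K$, which gives positivity at the vertices $(a,w)$ with $a\notin W$. For $a\in W$ we have $\varepsilon^{-2}K_v\Phi_a\to\mu_v$, which gives positivity when $w\neq v$. Hence $K_v$ supports $W\times v$. Also $K_v(\zeta)=K(\zeta)$.

Taking $K=H_S$ gives $H_{S\times v}$. A suitable combination of $F_S$ and $G$ serves as $F_{S\times v}$.

**(b) Copies of cells of $B$.** Let $K$ support a vertex set $W$ of $B$, with $K(c')>0$, and let $a\in\partial A$. Evaluating on the basis $p_a,n_a,c,\zeta,b$ gives

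$$\varepsilon^4K\Phi_a^{-1}\to K(c')\,\mu_a,\qquad K\Phi_a^{-1}(\zeta)=\varepsilon^{-3}K(\zeta').$$

Hence $K\Phi_a^{-1}$ supports $a\times W$. Put $H_{a\times T}=H_T\Phi_a^{-1}$ and $F_{a\times T}=F_T\Phi_a^{-1}$.

**(c) Quadrilaterals.** Let $e=a\tilde a\subset S$ and $f\subset T$ be boundary edges of the same sign. The four independent forms $H_S,D_e,F_S,G$ vanish on both $p_{\tilde a}-p_a$ and $n_{\tilde a}-n_a$. So the image of $\Phi_{\tilde a}-\Phi_a$ is spanned by $p_{\tilde a}-p_a$.

Put $d=\Phi_a^{-1}(p_{\tilde a}-p_a)$. Then $\varepsilon^4d\to\mu_a(p_{\tilde a})c'$. Subtract multiples of $H_T$ from $D_f$ and from $F_T$ to obtain forms $D$ and $F$ that vanish on $d$. Since $D_f(c')=0<H_T(c')$, we have $D\to D_f$, and so $D$ supports $f$.

Set $H_{e\times f}=D\Phi_a^{-1}$ and $F_{e\times f}=F\Phi_a^{-1}$. Under both $\Phi_a$ and $\Phi_{\tilde a}$ they pull back to $D$ and $F$. This gives the frame conditions at all vertices over $a$ and $\tilde a$. Evaluating on the basis $p_a,n_a,c,\zeta,p_{\tilde a}$ gives

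$$\varepsilon^3H_{e\times f}\to\frac{D_f(\zeta')}{D_e(\zeta)}\,D_e .$$

The coefficient is positive, so $H_{e\times f}$ is positive at all remaining vertices. This completes the frame of $\overline{A\,\square\,B}$.

**(d) Signs.** We sign $A\,\square\,B$ by $c^*=\zeta$ and $\zeta^*=c-\delta b$, where $\delta>0$ is small and is fixed before $\varepsilon$. By (a)–(c), the form $H$ of every face of $A\,\square\,B$ is positive on $\zeta$.

For a negative edge $e\subset S$ of $A$, choose $t>0$ so that $K=D_e+tH_S$ vanishes on $\zeta$. Then $K(c)>0$. By (a), $K_v$ supports $e\times v$, vanishes on $c^*$, and is positive on $\zeta^*$.

For a negative edge $f\subset T$ of $B$, choose $K=D_f+tH_T$ vanishing on $\zeta'$. By (b), $K\Phi_a^{-1}$ supports $a\times f$ and vanishes on $c^*$. It is negative on $\zeta^*$, since $\mu_a(\zeta^*)=-\delta$. So the signs alternate. ∎

**Corollary 5.** *Suppose a surface with an alternating frame has $\mathsf b$ boundary vertices, $\mathsf i$ interior vertices, $\mathsf e$ edges and $\mathsf f$ faces. Then there are closed framed surfaces whose numbers of vertices, edges and faces, suitably rescaled, tend to $(\mathsf i,\ \mathsf e,\ \mathsf f+\mathsf b/4)$.*

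*Proof.* Take the product of $s$ copies, closing it in the last step. Half of the boundary edges of each factor have each sign. So the result has

$$\mathsf b^{s-1}\big(\mathsf b+s\mathsf i,\ \ s\mathsf e,\ \ s\mathsf f+s\mathsf b/4\big)$$

vertices, edges and faces. Let $s\to\infty$. ∎

For one large even polygon the ratio tends to $(0,4,1)$, and Lemma 3 gives fatness tending to 9. To do better we need alternating surfaces with many interior edges but few interior vertices and few faces.

## 4. Alternating surfaces with many interior edges

In this section every signed frame comes with a further vector $o$ on which all $H_S$ and all $D_e$ are positive.

A boundary vertex $u$ is *exposed* if some form vanishes on $c,\zeta,p_u$ and is positive on $o$ and on all other $p_v$. A *defect* is a boundary vertex of degree 3 whose two boundary edges have the same sign.

We will create interior edges by folding many parallel copies of a surface like an accordion. This also creates defects, so we first show how to repair them.

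### 4.1 Repairing a defect

Let $uw$ be an edge and $K$ a form with $K(p_u)<0<K(p_w)$. To *cut $uw$ by $K$* is to create a vertex $x$ with the following vectors:

* $p_x$ is a positive combination of $p_u$ and $p_w$ in $\ker K$;
* $n_x$ is the vector of $n_u+\mathbb Rp_u$ in $\ker K$.

The frame equations hold at $x$ for each face containing $uw$. A form supporting a set $W$ vanishes on $\ell_x$ if $u,w\in W$, and is positive on $p_x$ otherwise.

**Lemma 6.** *Let $u$ be an exposed defect, with interior edge $uh$ and boundary edges $us,ut$. After possibly interchanging $s$ and $t$, we can replace the boundary path $s,u,t$ by a path $s,s_2,s_1,h',t',t$, and the edge $uh$ by $h'h$, so that the new surface has a signed frame with these properties:*

* *the signs alternate at the four new vertices;*
* *$ss_2$ and $t't$ have the signs of $su$ and $ut$, and all other old edges keep their signs;*
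* *the other vertices keep their vectors, and those that were exposed stay exposed.*

*Proof.* Let $S\ni s$ and $T\ni t$ be the two faces at $u$. We may assume that $us$ and $ut$ are positive.

Small perturbations of $c,\zeta$ preserve signs and exposedness. Indeed, each $D_e$ can be corrected by a small multiple of the form $H$ of its face. Each exposing form can be corrected because $c,\zeta,p_v$ are independent. So we may assume that $H_S,H_T$ are independent on $\langle c,\zeta\rangle$, and likewise $H_S,F_S$ and $H_T,F_T$. Scale so that $H_S(c)=H_T(c)=1$, and name the faces so that $H_T(\zeta)<H_S(\zeta)$.

Perturb the form exposing $u$ to a form $\nu$ that vanishes on $c,\zeta$, is negative on $p_u$, and is positive on $o$ and all other vertices. Choose a form $Z$ with $Z(c)=0$ and $Z(\zeta)=1$. For small $\varepsilon>0$ and much smaller $\theta\ge0$ put

$$K_1=\nu+\theta Z,\qquad K_2=K_1+\varepsilon(H_T-H_S).$$

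Cut $uh$ and $us$ by $K_1$, creating $h'$ and $s'$. Cut $ut$ by $K_2$, creating $t'$. Then delete $u$.

Both forms vanish on $\ell_{h'}$, and

$$K_1(p_{t'})=\varepsilon H_S(p_{t'})>0,\qquad K_2(p_{s'})=\varepsilon H_T(p_{s'})>0 .$$

So $K_1$ supports $h's'$ and $K_2$ supports $h't'$. Both vanish on $c$, and $K_2(\zeta)<0$.

First take $\theta=0$. Then $\nu$ vanishes at $h'$ and $s'$ and is positive on $o$ and all other vertices. The vectors $p_{h'},p_{s'},c,\zeta$ are independent, because $H_S,F_S$ are independent on $\langle c,\zeta\rangle$. Hence some form $\nu'$ near $\nu$ vanishes on $c,\zeta$, is negative at $s'$, and is positive on $o$ and all other vertices.

Now fix $\theta>0$ so small that $K_3=\nu'-\theta Z$ satisfies the same strict inequalities. Cut $s'h'$ and $s's$ by $K_3$, creating $s_1$ and $s_2$, and delete $s'$. The edges

$$ss_2,\quad s_2s_1,\quad s_1h',\quad h't',\quad t't$$

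are supported by $D_{us},K_3,K_1,K_2,D_{ut}$. These forms vanish on $c$, are positive on $o$, and have signs $+,-,+,-,+$.

Each new vector $p_x$ is a nonnegative combination of old ones in which $p_u$ has a positive coefficient. So the other exposed vertices stay exposed. ∎

### 4.2 The accordion

Say that a frame *has $k$ walls* if there are forms $\lambda_1,\dots,\lambda_k$ vanishing on $o$, and in each face a path $z_0,\dots,z_k$ of vertices of degree 2, such that $\lambda_i$ supports the union of the edges $z_{i-1}z_i$ over all faces. Each $z_i$ lies in only one face.

**Lemma 7.** *Let $\Sigma$ have an alternating frame with $k\ge3$ walls. Suppose it has $\mathsf f$ faces, $\mathsf i$ interior vertices, $\mathsf h$ interior edges and $\mathsf b$ boundary vertices. For every even $m\ge4$ there is a surface with an alternating frame and $k-2$ walls for which these numbers are*

$$m\mathsf f,\qquad m\mathsf i+\mathsf f,\qquad m(\mathsf h+\mathsf f),\qquad m(\mathsf b+\mathsf f)+2\mathsf f .$$

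*Proof.* **The surface.** Take $m$ copies of $\Sigma$, with vertices $(v,j)$ and faces $(S,j)$. For each face $S$, glue its copies as follows.

* Glue the pairs $\{1,2\},\{3,4\},\dots,\{m-1,m\}$ along $z_0z_1$.
* Glue the pairs $\{2,3\},\dots,\{m-2,m-1\}$ along $z_1z_2$.
* In copies $1$ and $m$, subdivide $z_1z_2$ by a vertex $u$, and glue along $z_1u$.

The copies of $z_1$ become one interior vertex of degree $m$. Its $m$ neighbours are boundary vertices of degree 3, which we call *tips*. We construct a signed frame in which the tips are exposed defects and the signs alternate at every other boundary vertex.

**Preparation.** Normalize so that $H_S(o)=1$ and $F_S(o)=0$. For a boundary edge $e\subset S$ put

$$\gamma_e=D_e-D_e(o)H_S .$$

If $e=z_{i-1}z_i$, then $\gamma_e$ is a positive multiple of $\lambda_i$. Indeed, both forms vanish on the hyperplane $\ell_{z_{i-1}}+\ell_{z_i}+\mathbb Ro$, and both are positive at the other vertices of $S$.

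If $e,e'$ are the two edges at a vertex $v\in S$ of degree 2, then

$$H_S,\ F_S,\ \gamma_e,\ \gamma_{e'}\quad\text{are independent.}\tag{2}$$

To see this, evaluate them on $o$, on $n_v$, and at the two neighbours of $v$.

Write $\xi=\lambda_1$ and $\eta=\lambda_2$. The signs alternate at $z_1$, so a positive combination of $D_{z_0z_1}$ and $D_{z_1z_2}$ vanishes on $\zeta$. It has the form

$$a_S\,\xi+b_S\,\eta+H_S,\qquad a_S,b_S>0.\tag{3}$$

After multiplying $\xi$ by a large constant, we may assume $a_S<b_S$ for every $S$.

**Faces.** For small $\varepsilon>0$ and $1\le j\le m$ define

$$H_{S,j}=H_S-2\varepsilon jF_S+\varepsilon^2j^2(\xi+\eta),$$

$$F_{S,j}=(-1)^j\big(F_S-\varepsilon j(\xi+\eta)\big)-\tfrac\varepsilon2(\xi-\eta).$$

Direct expansion gives two identities. If $i$ and $j$ have opposite parity, then

$$H_{S,j}-H_{S,i}=(-1)^j\varepsilon\,(i-j)\,(F_{S,j}-F_{S,i}).\tag{4}$$

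For all $i,j$, on the subspace $H_{S,j}=F_{S,j}=0$ we have

$$H_{S,i}=\varepsilon^2\big(d(d+1)\,\xi+d(d-1)\,\eta\big),\qquad d=(-1)^j(j-i).\tag{5}$$

**Copies of old vertices.** For $v\in S$, let $p_{v,j}\in p_v+\langle n_v,o\rangle$ and $n_{v,j}\in\langle n_v,o\rangle$ be the unique vectors satisfying the frame equations of $(S,j)$. They do not depend on the choice of $S\ni v$, because the restrictions of $H_S$ and $F_S$ to $\ell_v+\mathbb Ro$ do not. Also $p_{v,j}\to p_v$ as $\varepsilon\to0$.

If $v\notin S$, then $H_{S,i}(p_{v,j})>0$ by continuity. For $v\in S$ we use (5). The forms $\xi,\eta$ are nonnegative on $p_{v,j}$, and each vanishes there exactly when it vanishes on $p_v$. Hence $H_{S,i}(p_{v,j})\ge0$, with equality exactly in these cases:

* $i=j$;
* $v=z_1$;
* $v=z_0$ and $d=1$;
* $v=z_2$ and $d=-1$.

These are precisely the identifications made in the gluing. Identified vertices have equal vectors $p$. For $z_0$ and $z_2$ this follows from (4), and for $z_1$ we have $p_{z_1,j}=p_{z_1}$.

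At the interior vertex $z_1$, replace $n$ by a vector with $H_S=F_S=\xi+\eta=0$ and $\xi-\eta=-2/\varepsilon$. It exists by (2), and it satisfies the frame equations of all $m$ faces.

For each boundary edge $e\subset S$ of $\Sigma$ put

$$D_{e,j}=\gamma_e+tH_{S,j},$$

with $t$ chosen so that $D_{e,j}(c)=0$. Then $D_{e,j}\to D_e$, so $t>0$ and the sign is unchanged. At copies of the ends of $e$ this form equals $tH_{S,j}$. Therefore it is positive on all $p_{v,i}$ except those of the two ends of $(e,j)$.

**The vertex $u$.** By (2) there is a vector $\rho$ with

$$H_{S,1}(\rho)=F_{S,1}(\rho)=0,\qquad \xi(\rho)=m-2,\qquad\eta(\rho)=-m .$$

By (5), $H_{S,i}(\rho)=2\varepsilon^2(i-1)(m-i)$. By (4), $F_{S,m}(\rho)=0$. Put $p_u=p_{z_1}+\delta\rho$, where $\delta>0$ is small and is chosen after $\varepsilon$. Then $p_u$ satisfies the equations of $(S,1)$ and $(S,m)$, and all other face forms $H$ are positive on it. So is every $D_{e,j}$ whose edge $e$ does not contain this vertex $z_1$.

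Choose $\delta'>0$ so that $\gamma=\eta+\delta'\lambda_3$ vanishes on $p_u$. For $j\in\{1,m\}$, give the edge from $u$ to $(z_2,j)$ the form $\gamma+tH_{S,j}$ that vanishes on $c$. It vanishes on $p_u$ and on $\ell_{(z_2,j)}$, and it is positive at $z_1$. As $\delta\to0$ it tends to a positive multiple of $D_{z_1z_2,j}$. So it is positive on $o$ and at all other vertices, and it has the sign of $z_1z_2$.

**The vectors $n$ at tips.** Consider a tip between $(S,j)$ and $(S,i)$. The forms of its two boundary edges are built from one common form $\gamma^*$, which is either some $\gamma_e$ or $\gamma$. Choose the vector $n$ of the tip so that

$$H_{S,j}(n)=H_{S,i}(n)=\gamma^*(n)=0,\qquad F_{S,j}(n)=1 .$$

By (4), also $F_{S,i}(n)=1$.

This choice is possible because the four forms are independent. By (4), their span is also spanned by $H_{S,j},F_{S,j},\gamma^*$ and a fourth form. That form is $\xi$, $\eta$ or $m\xi+(m-2)\eta$, according as the tip comes from $z_0$, $z_2$ or $u$. Independence now follows from (2) and continuity.

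We have a signed frame. The tips are defects, and the signs alternate everywhere else on the boundary.

**The tips are exposed.** Consider a tip $(v,j)$ with $v\in\{z_0,z_2\}$, and let $e,e'$ be the edges of $\Sigma$ at $v$. They have opposite signs, so a positive combination of $D_{e,j}$ and $D_{e',j}$ vanishes on $c$ and $\zeta$. It vanishes at the tip and is positive on $o$ and at all other copies of old vertices. For small $\delta$ it is positive at the vertices $u$ as well. So it exposes the tip.

For the tip $u$, apply the same construction at $z_1$ with $j=1$. It gives a form $\mu=a\xi+b\eta+H_{S,1}$ close to (3), so $0<a<b$. Hence $\mu(\rho)=a(m-2)-bm<0$. Thus $\mu$ is zero at $z_1$, is negative and of order $\delta$ at $u$, and is positive and bounded away from zero elsewhere. Take a form that vanishes on $c,\zeta$ and is positive on $p_{z_1}$. Adding a suitable small positive multiple of it to $\mu$ gives a form exposing $u$.

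**Repair and count.** Apply Lemma 6 to each of the $m\mathsf f$ tips in turn. The result is alternating.

The forms $\lambda_3,\dots,\lambda_k$ are walls of the new frame. Before the repairs each $\lambda_i$ supports the copies of its edges, because $\lambda_i(o)=0$ and because $\gamma^*$ is a multiple of $\lambda_3$ at the tips $(z_2,j)$. Repairing such a tip shortens its two boundary edges inside $\ker\lambda_3$. Their new ends $s_2,t'$ have degree 2 and take the place of $(z_2,j)$ in the paths. Every other value of these forms at a new vertex is positive, by the description of cutting.

Each old face contributes one new interior vertex and $m$ new interior edges. Its $3m$ copies of $z_0,z_1,z_2$ are replaced on the boundary by $(z_2,1)$, $(z_2,m)$ and four vertices for each of the $m$ tips. This gives the stated numbers. ∎

### 4.3 Proof of Theorem 1

We start with a single $n$-gon, where $n=2r+2$. Write $U=\mathbb R^3\oplus\mathbb R\zeta\oplus\mathbb Ro$, and let $F$ and $H$ be the last two coordinates.

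Let $p_0,\dots,p_{n-1}\in\mathbb R^3$ span a cone over a convex $n$-gon, with indices modulo $n$, and let $q$ be an interior vector of this cone. Let $\bar\lambda_i$ be the form that vanishes on $p_{i-1},p_i,\zeta,o$ and equals 1 on $q$. Put

$$\lambda_i=\bar\lambda_i+(-1)^iF,\qquad D_i=\lambda_i+H,\qquad c=o-q .$$

Choose $n_i\in\zeta+\mathbb R^3$ in $\ker\lambda_i\cap\ker\lambda_{i+1}$. This is an alternating frame with the $2r+1$ walls $\lambda_1,\dots,\lambda_{n-1}$.

Apply Lemma 7 $r$ times with the same $m$. The result has

$$(\mathsf f,\ \mathsf i,\ \mathsf h,\ \mathsf b)=m^r\Big(1,\ \frac rm,\ r,\ 3r+2+\frac{2r}m\Big)$$

and $\mathsf e=\mathsf h+\mathsf b$ edges. As $m,r\to\infty$,

$$\frac4{rm^r}\,\big(\mathsf i,\ \mathsf e,\ \mathsf f+\mathsf b/4\big)\longrightarrow(0,16,3).$$

By Corollary 5 there are closed framed surfaces whose rescaled face numbers tend to $(0,16,3)$. Lemma 3, with $M$ large enough for each of them, gives polytopes whose rescaled vectors tend to $(0,16,19,3;64)$. ∎

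## 5. Fat tilings

### 5.1 Fibonacci cells

Let $\varphi=(1+\sqrt5)/2$, and let $q_0,q_1,q_2,q_3,\ldots=1,1,2,3,\dots$ be the Fibonacci numbers. Put

$$\delta_i=q_{i+1}-\varphi q_i=(-1)^{i+1}\varphi^{-i-1}.$$

Then

$$-\tfrac12<\delta_2<\delta_4<\cdots<0<\cdots<\delta_3<\delta_1<\tfrac12 .\tag{6}$$

For $0\le n\le N$ take the point

$$x_n=(\cos2\pi n\varphi,\ \sin2\pi n\varphi,\ h_n).$$

Choose the heights in turn so that $x_n$ lies above every plane through three earlier points. We refer to the points by their indices. The choice of heights gives the following rule.

> (∗) If two chords cross in vertical projection, the one containing the largest of the four indices passes above the other.

For $n\ge2$ define $k=k(n)$ by $q_k\le n<q_{k+1}$. Put $s_i=n-q_i$ and

$$Y_n=\operatorname{conv}\{x_n,x_{s_1},\dots,x_{s_k}\}.$$

The set $Y_2$ is a triangle. For $n\ge3$, $Y_n$ is a simplicial 3-polytope.

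Measured in full turns from $n$, the point $s_i$ lies at angle $\delta_i$. So (6) gives the cyclic order of the vertices of $Y_n$. From this order and (∗) we can read off the faces of $Y_n$.

* The upper faces form the fan from $n$. They are
$$\Delta(n,i)=\{n,\ n-q_{i-1},\ n-q_{i+1}\},\qquad1\le i\le k-1 .$$
* The lower faces are the *ear* $\{n,s_{k-1},s_k\}$ and the zigzag *strip* of triangles $\{s_i,s_{i+1},s_{i+2}\}$, $1\le i\le k-2$.

Indeed, both lists triangulate the projected polygon. In the first, each diagonal contains the largest index of its quadrilateral. In the second, no diagonal does.

The Fibonacci recurrence gives the key identity

$$\{s_i,s_{i+1},s_{i+2}\}=\Delta(n-q_i,\ i).\tag{7}$$

Thus each triangle of the strip is an upper face of an earlier $Y_m$, and the upper face $\Delta(m,i)$ is used only by $Y_{m+q_i}$.

**Lemma 8.** *The polytopes $Y_2,\dots,Y_n$ and their faces form a polytopal complex. Its union $X_n$ is the region between two triangulated graphs over the polygon $\Pi_n$ spanned by the projections of $0,\dots,n$. The bottom consists of the ears. The top consists of the triangles $\Delta(m,i)$ with $m\le n<m+q_i$.*

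*Proof.* We first check a standard fact about continued fractions: $s_{k-1}$ and $s_k$ are the two neighbours of $n$ on the circle among $0,\dots,n-1$.

For $1\le q\le n$, the point $n-q$ lies at the angles $p-\varphi q$, $p\in\mathbb Z$. Write

$$(p,q)=a(q_k,q_{k-1})+b(q_{k+1},q_k).$$

Here $a,b$ are integers, since the determinant is $\pm1$. As $0<q<q_{k+1}$, exactly one of $a,b$ is positive. The numbers $\delta_{k-1},\delta_k$ have opposite signs. Therefore $p-\varphi q=a\delta_{k-1}+b\delta_k$ does not lie strictly between them, which proves the fact.

Now use induction on $n$; the case $n=2$ is clear. By the fact, the ear of $Y_n$ projects onto the triangle added to $\Pi_{n-1}$ to form $\Pi_n$. By (7), the strip of $Y_n$ is part of the top of $X_{n-1}$. So $Y_n$ rests on $X_{n-1}$ and meets it exactly in the strip. This gives the stated top and bottom.

For $m<n$, the set $Y_n\cap Y_m$ is a union of common faces. It is also convex, so it is a single common face. ∎

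The complex $X_N$ has $N+1$ vertices and $N-2$ three-dimensional cells. Its edges are the pairs $\{n,n-q_i\}$. Its number of edges and its number of vertex–cell incidences are both

$$\sum_{n\le N}k(n)+O(N)=N\log_\varphi N+O(N).$$

### 5.2 Proof of Theorem 2

By (∗), the bottom of $X_N$ is convex across each of its diagonals, so it is the lower hull of $x_0,\dots,x_N$.

Choose a point $t$ over the interior of $\Pi_N$, so high that central projection from $t$ gives the same planar picture as vertical projection. Cone the $N-1$ top triangles to $t$. Together with $X_N$, these tetrahedra subdivide the simplicial polytope

$$Q=\operatorname{conv}\{x_0,\dots,x_N,t\}.$$

**Part 1.** Choose a generic tetrahedron containing $Q$ in its interior. Add its four vertices one at a time, each time coning over the visible boundary triangles. This adds $O(N)$ cells and gives the required subdivision.

**Part 2.** Take a periodic triangulation of ℝ³ and insert an affine copy of this subdivision into each tetrahedron, periodically. The boundaries are undivided, so the tiling is face-to-face. Each period has $O(N)$ vertices and tiles, and $\Omega(N\log N)$ edges and vertex–tile incidences.

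**Part 3.** Place $Q$ in the hyperplane of ℝ⁴ with last coordinate 1, and take the cones over its cells. Add a ray $\omega$ opposite to an interior point of $Q$, and join it to the cones over the boundary faces of $Q$. This is a complete fan. It defines a strongly regular 3-sphere, which has the stated $f$-vector by the counts above and Euler's relation.

We use the following criteria for strongly regular 3-spheres [H, §2.3].

* An order of the facets is a shelling if each facet except the first and the last meets the union of its predecessors in a closed disc.
* An order of the vertices is a dual shelling if the following holds for each vertex except the first and the last. The part of its vertex figure covered by the open stars of its predecessors is a union of open vertex stars of the figure, and is an open disc.

For the shelling, first list $Y_3,\dots,Y_N$. Each one after the first meets its predecessors in its strip. Next list the cones to $t$, following a shelling of the top triangulation. Finally list the cones to $\omega$, following a shelling of $\partial Q$. Each of these tetrahedra except the last meets its predecessors in its base and at most two side triangles, which is a disc.

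For the dual shelling, order the vertices of $Q$ by a generic linear function and put $\omega$ last. Let $v$ be a vertex of $Q$ other than the first. By convexity, a face containing $v$ and an earlier vertex contains a descending edge at $v$. So the relevant part $O$ of the vertex figure is the union of the open stars of the descending edges. It is nonempty.

The vertex figure is a convex polygon divided into convex cells, together with a cone over its boundary. A line separates the descending vertices of this polygon from the ascending ones. On either side of the line the vertices induce a connected graph, since from each of them one can walk monotonically to the farthest corner of the polygon. Hence $O$ is connected, and so is its complement, which contains the cone point. Therefore $O$ is an open disc. ∎
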